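\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}

\title{A Stretched-Exponential Lower Bound for\\ Dimension Reduction in $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
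Johnson and Lindenstrauss asked in 1984 what remains of their lemma outside Hilbert space.
We prove that for every $1<p<\infty$, $p\ne2$, and every constant distortion,
some $n$-point subsets of $\ell_p$ embed into $\ell_p^d$ only if $d\ge\exp((\log n)^c)$,
where $c>0$ does not depend on $n$.
For $p<2$, this holds even for distortion $(\log n)^c$.
Together with a recent upper bound, this determines the optimal dimension
up to the constant in the exponent of $\log n$.
The main ingredient is a recursive construction of a linear hash function with a logarithmic seed,
whose collisions are accounted for by polynomially many local and unlikely events.
\end{abstract}

\section{Introduction}

The Johnson--Lindenstrauss (JL) Lemma~\cite{JL84} embeds every $n$-point subset of $\ell_2$
into $O(\log n)$ dimensions with constant distortion,
and thereby turns bounds that depend on the dimension into bounds that depend on $\log n$.
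Whether anything similar is possible in $\ell_p$ is one of the basic questions about these spaces,
see \cite[Problem~3]{JL84} and \cite[Question~13]{Naor18}.

For some problems, $\ell_p$ behaves as if the answer were positive.
Krauthgamer, Petruschka and Sapir~\cite{KPS25} showed that for $p>2$,
an $n$-point subset of $\ell_p^d$ has Lipschitz decompositions with parameter $O_p(\sqrt{\min\{\log n,d\}})$,
which is exactly what a JL Lemma in $\ell_p$ would give when combined with the $O_p(\sqrt d)$ bound of~\cite{Naor17}.
Their proof is a recursive reduction to $\ell_2$, and it lowers the dimension only after arriving there.
We show that a single embedding cannot come close to this.
The dimension it needs is exponential in a fixed power of $\log n$.

\subsection{Dimension Reduction}

\begin{definition}
A set $X\subset\ell_p$ embeds into $\ell_p^d$ with \emph{distortion} $D$ if there is a map $f:X\to\ell_p^d$ such that
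\[
  \|x-y\|_p\le\|f(x)-f(y)\|_p\le D\|x-y\|_p\qquad\text{for all }x,y\in X.
\]
Let $d_p(n,D)$ be the least $d$ for which every $n$-point subset of $\ell_p$ has such an embedding.
\end{definition}

The map $f$ may be nonlinear and may depend on $X$.
Our first theorem, proved in Section~\ref{sec:below}, handles $p<2$.

\begin{theorem}\label{thm:below}
For every $1<p<2$ there is $c>0$ such that for all sufficiently large $n$,
\[
  d_p\big(n,(\log n)^c\big)\ \ge\ \exp\big((\log n)^c\big).
\]
\end{theorem}

Our second theorem, proved in Section~\ref{sec:above}, handles $p>2$.

\begin{theorem}\label{thm:above}
For every $2<p<\infty$ there is $c>0$ such that for every $D\ge1$ and all sufficiently large $n$,
\[
  d_p(n,D)\ \ge\ \exp\big((\log n)^{c/\log(2D)}\big).
\]
\end{theorem}

Table~\ref{table:known} compares these bounds with earlier ones.
Polynomial lower bounds are known for $p=1$~\cite{BC05,LN04}, and for all $p\ne2$ when $f$ must be linear~\cite{LMN05}.
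For unrestricted embeddings and $p>2$, Naor and Ren~\cite{NR26} recently proved a lower bound of $(\log n)^{p/2-o(1)}$.
This rules out dimension $O(\log n)$, but it leaves room for polylogarithmic dimension.
For $1<p<2$, they conjectured that $O(\log n)$ dimensions do not suffice,
and Theorem~\ref{thm:below} confirms this in a strong form.
In the other direction, it was recently shown in~\cite{OpenAI26} that for every fixed $D>1$,
\[
  d_p(n,D)\le\exp\big(O((\log n)^{\gamma(p)})\big),
\]
where $\gamma(p)=2-p$ for $p<2$ and $\gamma(p)=1-2/p$ for $p>2$.
Our theorems show that the form of this upper bound is the correct one.

\begin{table}[t]
\centering
\begin{tabular}{llll}
\toprule
Range & Distortion & Dimension $d_p(n,D)$ & Reference\\
\midrule
$p=2$ & fixed $D>1$ & $\Theta(\log n)$ & \cite{JL84}\\
$p=1$ & fixed $D>1$ & $\ge n^{\Omega(1/D^2)}$ & \cite{BC05,LN04}\\
\midrule
$1<p<2$ & fixed $D>1$ & $\ge\Omega(\log n)$ & volume argument\\
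 & $D\le(\log n)^c$ & $\ge\exp((\log n)^c)$ & Theorem~\ref{thm:below}\\
 & fixed $D>1$ & $\le\exp(O((\log n)^{2-p}))$ & \cite{OpenAI26}\\
\midrule
$2<p<\infty$ & fixed $D>1$ & $\ge(\log n)^{p/2-o(1)}$ & \cite{NR26}\\
 & fixed $D>1$ & $\ge\exp((\log n)^{c/\log(2D)})$ & Theorem~\ref{thm:above}\\
 & fixed $D>1$ & $\le\exp(O((\log n)^{1-2/p}))$ & \cite{OpenAI26}\\
\bottomrule
\end{tabular}
\caption{Bounds for dimension reduction in $\ell_p$. The constant $c>0$ depends only on $p$.}
\label{table:known}
\end{table}

\begin{corollary}\label{cor:tight}
For every $p\in(1,\infty)\setminus\{2\}$ and $D>1$ there is $c>0$ such that for all sufficiently large $n$,
\[
  (\log n)^{c}\ \le\ \log d_p(n,D)\ \le\ (\log n)^{1-c}.
\]
\end{corollary}
\begin{proof}
Combine Theorems~\ref{thm:below} and~\ref{thm:above} with the upper bound above, in which $\gamma(p)<1$.
\end{proof}

\begin{remark}
Every $d$-dimensional subspace of $L_p$ embeds into $\ell_p^{\poly(d)}$ with distortion $2$~\cite{BLM89}.
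Both theorems therefore remain true, with a smaller $c$,
if the target may be an arbitrary $d$-dimensional subspace of $L_p$.
\end{remark}

\subsection{Certified Sketches}

Our point sets consist of real functions on a Boolean cube.
We first consider a linear problem on the cube $\F_2^k$, in which a subspace is revealed gradually
and the image of each vector must be fixed as soon as it is revealed.
Initially the subspace is spanned by a set $\Gamma$ of characters.
In each of $k$ rounds, one more coordinate of the cube is fixed,
and the restrictions of these characters to the resulting subcube are added.
Section~\ref{sec:online} shows that an embedding of a suitable set of $\exp(\poly(k|\Gamma|))$ points
provides a strategy for this problem.

The natural strategy evaluates every function at $d$ sample points,
and it becomes unbounded after about $\log d$ rounds, when a subcube isolates a sample point.
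The embedding can try to avoid this by slowly fading out its old coordinates while bringing in new ones.
We need a set $\Gamma$ of size $\poly(k)$ that makes such fading impossible, even at rate $1/k$ per round.

We obtain $\Gamma$ from a random linear hash function on $\F_2^k$
whose seed and output both have $O(\log k)$ bits.
Such functions are easy to construct, but we also need a \emph{certificate} that collisions are rare.
It writes the indicator of a collision as a signed sum of $\poly(k)$ events,
each of which involves only $O(\log k)$ linear functionals
and forces some of them to take an unpredictable value.
Square-function estimates show that a bounded operator on $L_p$, $p\ne2$, can hardly notice such an event.

This plan borrows several ideas.
Repeated halving of supports is the mechanism behind the lower bound for $\ell_1$~\cite{BC05,LN04}.
Following a trace-like quantity through a chain of small changes goes back to Enflo~\cite{Enflo73},
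and the use of square functions to exploit many different directions is in the spirit of Fefferman~\cite{Fefferman71}.
The passage from finite sets to linear maps is a variant of Bourgain's discretization argument~\cite{Bourgain87,GNS12}.
The sources of the recursive construction are noted in Section~\ref{sec:sketch}.

\section{Preliminaries}

Logarithms are to base $2$, and normed spaces are real.
The exponent $p$ is fixed, and so is an integer $m\ge1$, chosen later as a function of $p$, such that $m+1$ is a power of $2$.
All constants, including those in $O(\cdot)$ and $\poly(\cdot)$, may depend on $p$ and $m$.

We write $\Omega=\F_2^k$ for the space of column vectors and $V=\F_2^k$ for the space of row vectors,
viewed as linear functionals on $\Omega$, with standard basis $e_1,\dots,e_k$.
The row space of a matrix $B$ is $\row(B)$.
The space $L_p(\Omega)$ carries the uniform probability measure, and is isometric to $\ell_p^{2^k}$.
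Its characters are $\chi_\gamma(\omega)=(-1)^{\gamma\omega}$ for $\gamma\in V$.
We use the following classical inequality.

\begin{lemma}[\cite{MZ39}]\label{lem:MZ}
Let $T$ be a linear map from a subspace of $L_p(\Omega)$ to $\ell_p^d$,
and let $f$ be a random element of that subspace with finitely many values. Then
\[
  \sum_{r=1}^d\big(\E (Tf)_r^2\big)^{p/2}\le\|T\|^p\,\big\|(\E f^2)^{1/2}\big\|_p^p.
\]
\end{lemma}
\begin{proof}
If $f=f_i$ with probability $\pi_i$, apply $T$ to $\sum_i\sqrt{\pi_i}\,g_if_i$ with independent standard Gaussians $g_i$,
and compare the expected $p$-th powers of the norms.
\end{proof}

For $p>2$ only, we also use a PCP of proximity whose proof is a linear function of the input.

\begin{theorem}[{\cite[Theorem~3.3 and Section~8.4]{BGHSV06}}]\label{thm:pcpp}
There are absolute constants $q\in\mathbb N$ and $\delta>0$ with the following property.
For every linear subspace $\mathcal C\subseteq\F_2^M$, there are a linear map $\pi:\mathcal C\to\F_2^{\poly(M)}$
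and a nonadaptive verifier that uses $O(\log M)$ random bits and reads at most $q$ bits of a pair $(w,w')$, such that
\begin{itemize}
\item it always accepts $(w,\pi(w))$ for $w\in\mathcal C$; and
\item if it accepts $(w,w')$ with probability at least $1-\delta$,
then $w$ agrees with some element of $\mathcal C$ on at least $0.9M$ coordinates.
\end{itemize}
\end{theorem}

\section{Recursive Construction of Certified Sketches}\label{sec:sketch}

In this section, we define certified sketches and construct them with logarithmic seed length and width.

Associate a formal symbol $[U]$ with every subspace $U\subseteq V$,
and consider real linear combinations of these symbols, with the commutative product $[U][U']=[U+U']$.
We abbreviate $[B]=[\row(B)]$ for a matrix $B$, and identify a vector with its span.
A \emph{random} object is a function of a finite string of uniform bits, called the \emph{seed}.
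Identities and dimension bounds for random objects are required to hold for every seed.

\begin{definition}[Atom]\label{def:atom}
An \emph{atom of order $\beta$} is an expression
\[
  \mu=[P]\sum_{i=1}^{\ell}\epsilon_i[M_iB],
\]
where the subspace $P\subseteq V$, the $a\times k$ matrix $B$, and the matrices $M_i$ with $a$ columns are random,
while $\ell$, the signs $\epsilon_i$, and $a\le(m+2)\beta$ are fixed.
Its \emph{profile} $\phi(v)=\sum_i\epsilon_i\one[M_iv=0]$, a random function on $\F_2^a$, must satisfy
\begin{enumerate}
\item[(i)] $|\phi|\le1$ and $|\supp\phi|\le2^\beta$; and
\item[(ii)] $\Pr[\phi(v)\ne0\mid B]\le2^{-m\beta}$ for every $v\in\F_2^a$.
\end{enumerate}
The atom has \emph{length} $\ell$ and \emph{width} $a+\max\dim P$.
It has \emph{locality} $\lambda$ if a fixed set of at most $\lambda$ seed bits determines $B,M_1,\dots,M_\ell$.
\end{definition}

\begin{definition}[Certified sketch]
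A \emph{$b$-certificate} for a random combination of symbols
is a representation of it as a sum of atoms whose orders lie in $[b,2b]$.
Its length is the sum of their lengths, and its width and locality are the maxima of theirs.
A \emph{$b$-sketch} of $\F_2^k$ is a random subspace $S\subseteq V$,
together with a $b$-certificate for $[S]-[S+e_i]$ for each $i\le k$.
It has width $s$, length $\ell\ge1$ and locality $\lambda$
if $\dim S<s$ and these three numbers bound the corresponding parameters of every certificate.
\end{definition}

To interpret the definition, think of $[U]$ as the indicator that all functionals in $U$ vanish at a point $\omega$.
Then $[S]-[S+e_i]$ indicates that $\omega$ hashes to zero although $\omega_i\ne0$.
An atom can be nonzero only if $B\omega\in\supp\phi$, which by~(ii) is unlikely for every fixed $\omega$.

\begin{theorem}\label{thm:sketch}
There is a constant $C$ such that for all sufficiently large $k$ and every power of four $b\in[C\log k,\log^2k]$,
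there is a $b$-sketch of $\F_2^k$ with width $O(b)$, seed length $O(b)$, and length $k^C$.
\end{theorem}

We first outline the proof.
An algebraic sketch shrinks the dimension by a power,
and sketches can be composed, much as PCPs are~\cite{AS98}.
A plain recursion has $\Theta(\log\log k)$ levels and spends $\Theta(b)$ seed bits on each, which is too much.
Instead, at level $j$ we use $j^2$ independent sketches of order only $b/j^2$, and multiply their certificates.
This signed form of error reduction is reminiscent of weighted pseudorandom generators~\cite{BCG20}.
Each atom then has locality $O(b)$, because $\sum_jj^{-2}$ converges, and so all levels can share a single short seed.
The repetitions prevent the width from dropping all the way to $O(b)$,
but three rounds of the whole recursion bring it to $o(b\log b)$.
A different, combinatorial sketch removes the remaining factor.

\subsection{Operations on Sketches}

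\begin{observation}\label{obs:atoms}
Atoms are closed under the following operations.
\begin{enumerate}
\item[(a)] Multiplication by $\pm[U]$, for an arbitrary random subspace $U$.
The width grows by at most $\max\dim U$, and the other parameters are unchanged.
\item[(b)] Multiplication of two atoms with independent seeds.
The orders, widths and localities add, and the lengths multiply.
\item[(c)] The homomorphism $[U]\mapsto[\iota(U)]$,
where $\iota$ is a linear map determined by $\rho$ further independent bits.
The locality grows by at most $\rho$, the order is unchanged, and the length and width do not grow.
\end{enumerate}
\end{observation}
\begin{proof}
In (a), only $P$ and the signs change.
In (b), stack the two matrices $B$ and use block-diagonal matrices $M_i$.
The new profile is the tensor product of two profiles that are independent given the stacked matrix.
In (c), apply $\iota$ to $P$ and to the rows of $B$.
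Condition~(ii) holds given the pair $(B,\iota)$, and hence given any function of it.
\end{proof}

Applying (c) to a coordinate projection, we see that a sketch of $\F_2^k$ gives a sketch of $\F_2^{k'}$ for every $k'\le k$.
The next lemma passes from single vectors to subspaces.

\begin{lemma}\label{lem:absorb}
Let $S$ be a random subspace and $v_1,\dots,v_h$ random vectors,
such that each $[S]-[S+v_i]$ has a certificate of length at most $\ell$ and width at most $s$.
Let $N\subseteq\spn(v_1,\dots,v_h)$ be any random subspace of dimension at most $f$.
Then $[S]-[S+N]$ has a certificate of length at most $2fh\ell$ and width at most $s+f$,
whose atoms have the same orders and localities as the given ones.
\end{lemma}
\begin{proof}
Write $f$ generators of $N$ as combinations of the $v_i$.
Starting from $f$ zero vectors, add the $fh$ terms one at a time, where some terms may be zero.
If $N'$ and $N''$ are the spans before and after adding a multiple of $v_i$, then $N'+v_i=N''+v_i$, and thus
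\[
  [S+N']-[S+N'']=\big([S]-[S+v_i]\big)\big([N']-[N'']\big).
\]
Sum these identities and use Observation~\ref{obs:atoms}(a).
\end{proof}

\begin{lemma}[Composition]\label{lem:compose}
Let $S$ be a $\beta$-sketch of $\F_2^k$ with width $s$, length $\ell$ and seed length $\rho$.
Let $S'$ be an independent $b$-sketch of $\F_2^s$ with width $s'$, length $\ell'$ and locality $\lambda'$,
and set $a=2(m+2)\beta$.
Then there is a subspace $\overline S\subseteq\F_2^k$, determined by the two seeds and of dimension less than $s'$,
such that for every standard basis vector $e$,
\[
  [\overline S]-[\overline S+e]=\xi+\xi'.
\]
Here $\xi$ is the certificate of $[S]-[S+e]$ with only the subspaces $P$ of its atoms changed,
and $\xi'$ has a $b$-certificate of length at most $8s(s'+a)\ell\ell'$ and locality $\lambda'+\rho$.
All these atoms have width at most $2s'+a$.
\end{lemma}
\begin{proof}
For each subspace $W\subseteq V$ of dimension at most $s$, fix a linear map $\iota_W:\F_2^s\to V$ with image $W$,
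and let $\overline W=\iota_W(S')\subseteq W$.
Suppose $W$ is determined by the seed of $S$, and $N\subseteq W$ is any random subspace of dimension at most $f$.
By Observation~\ref{obs:atoms}(c) and Lemma~\ref{lem:absorb},
$[\overline W]-[\overline W+N]$ has a $b$-certificate of length at most $2fs\ell'$,
width at most $s'+f$, and locality $\lambda'+\rho$.

Now let $P$ and $Z$ be determined by the seed of $S$, with $\dim Z\le a$ and $\dim(P+Z)\le s$.
Choose $N\subseteq P$ of dimension at most $s'$ such that $N+Z=\overline{P+Z}+Z$. Then
\[
  [\overline{P+Z}]-[\overline P+Z]
  =\Big([\overline{P+Z}]-[\overline{P+Z}+\overline P+Z]\Big)-[Z]\Big([\overline P]-[\overline P+N]\Big).
\]
The previous paragraph applies to both parentheses.
Hence $[\overline{P+Z}]$ can be replaced by $[\overline P][Z]$,
at the cost of a $b$-certificate of length at most $4s(s'+a)\ell'$ and width at most $2s'+a$.

Finally, apply the linear map $[W]\mapsto[\overline W]$ to both sides of the identity that certifies $[S]-[S+e]$.
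Replace $[\overline{S+e}]$ by $[\overline S+e]$, and every $[\overline{P+\row(M_iB)}]$ by $[\overline P][M_iB]$.
There are at most $\ell+1\le2\ell$ replacements.
\end{proof}

\subsection{Two Basic Sketches}

Both basic sketches use atoms of the form $[P]([MB]-[B])$, whose profile is the indicator of $\ker M\setminus\{0\}$.
When $\row(MB)\subseteq P$, such an atom equals $[P]-[P+\row(B)]$.
We identify the field of size $2^\beta$ with $\F_2^\beta$.
For an $\F_2$-linear function $G$ of $\omega$, let $\langle G\rangle\subseteq V$ be the span of its output bits.

\begin{lemma}\label{lem:algebraic}
For all integers $1\le u\le\beta$, there is a $\beta$-sketch of $\F_2^{(m+2)^u\beta}$
with width $(u+3)(m+1)^u\beta$, length $2^{O(u)}$ and seed length $(m+1)\beta$,
all of whose atoms have order exactly $\beta$.
\end{lemma}
\begin{proof}
Let $\F$ be the field of size $2^\beta$.
Take $u$ blocks of variables $(X_j,Y_j)=(X_{j,1},\dots,X_{j,m},Y_j)$, for $0\le j<u$.
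View $\omega$ as the list of coefficients of a polynomial $F$ over $\F$ that is affine in each block.
The seed is $(\alpha,\zeta)\in\F^m\times\F$. For $I\subseteq\{0,\dots,u-1\}$, define
\[
  L_j(X_j)=\zeta^{2^j}+\sum_{i=1}^m\alpha_i^{2^j}X_{j,i},\qquad
  F_I=\Big(\prod_{j\in I}\partial_{Y_j}\Big)F,\qquad
  G_I(X)=F_I(X,L(X)).
\]
Each $G_I$ is affine in each $X_j$, so $\dim\langle G_I\rangle\le(m+1)^u\beta$.
The sketch is $S=\langle G_\emptyset\rangle$.

For $x\in\F^m$, let $X(x)$ be the point with $X_{j,i}=x_i^{2^j}$.
This substitution sends the $(m+1)^u$ possible monomials of $G_I$
to distinct monomials in $x$ whose individual degrees are less than $2^u\le|\F|$.
These are linearly independent as functions on $\F^m$.
We can thus fix a set $\mathcal X\subseteq\F^m$ of size $(m+1)^u$
such that the values $G_I(X(x))$, $x\in\mathcal X$, linearly determine $G_I$.

Fix $I$, an index $j\notin I$, and $x\in\mathcal X$. Define matrices $B$ and $M$ by
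\begin{align*}
  B\omega&=\big(\partial_{X_{j,1}}F_I,\dots,\partial_{X_{j,m}}F_I,\partial_{Y_j}F_I\big)\big(X(x),L(X(x))\big),\\
  M(v_1,\dots,v_m,c)&=\big(v_i+\alpha_i^{2^j}c\big)_{i\le m}.
\end{align*}
The coordinates of $L(X(x))$ are $y,y^2,y^4,\dots$, where $y=\zeta+\sum_i\alpha_ix_i$.
Therefore $B$ depends only on $y$, which is independent of $\alpha$.
The kernel of $M$ has size $2^\beta$, and each of its nonzero vectors determines $\alpha$.
It follows that $[P]([MB]-[B])$ is an atom of order $\beta$ for every random $P$.
By the chain rule, $MB\omega$ is the gradient of $G_I$ in the block $X_j$ at the point $X(x)$,
so $\row(MB)\subseteq\langle G_I\rangle$.
The last entry of $B\omega$ is $G_{I\cup\{j\}}(X(x))$, and together with $MB\omega$ it determines $B\omega$.

If $P\supseteq\langle G_I\rangle$, then adding $\row(B)$ for all $x\in\mathcal X$, one at a time,
writes $[P]-[P+\langle G_{I\cup\{j\}}\rangle]$ as a sum of $(m+1)^u$ atoms.
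Starting from $S$ and adding the indices of a given set $I$ one at a time,
we obtain a certificate for $[S]-[P_I]$ with at most $u(m+1)^u$ atoms,
where $P_I\supseteq\langle G_I\rangle$ and $\dim P_I\le(u+1)(m+1)^u\beta$.
For any random vector $v_I\in\langle G_I\rangle$,
multiplying by $[0]-[v_I]$ turns it into a certificate for $[S]-[S+v_I]$.
Finally, Taylor's formula $F=\sum_IG_I\prod_{j\in I}(Y_j-L_j)$
shows that each standard basis vector is a sum $\sum_Iv_I$ with $v_I\in\langle G_I\rangle$.
Apply Lemma~\ref{lem:absorb} with $f=1$ and $h=2^u$.
The resulting width is at most $(u+1)(m+1)^u\beta+(m+1)\beta+2$.
\end{proof}

The second sketch compresses by an unbounded factor, while its width and seed length remain $O(b)$.
Like a Ruzsa--Szemer\'edi graph~\cite{RS78}, it rests on a family of large induced matchings,
here the directed edges of a hypercube that point in a given direction.

\begin{lemma}\label{lem:cube}
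Let $b=4^L$ be sufficiently large.
There is a $b$-sketch of $\F_2^{Lb}$ with width $O(b)$, seed length $O(b)$, and length $4$.
\end{lemma}
\begin{proof}
Let $\kappa=2^{L-1}/(m+1)$, and let $\F$ be the field of size $2^{b/\kappa}$.
Fix distinct points $x_i\in\F$ indexed by $i\in\{0,1\}^L$,
and write $i^{(j)}$ for $i$ with its $j$-th bit flipped.
View $\omega$ as a list of univariate polynomials $F_1,\dots,F_L$ over $\F$, each of degree less than $\kappa$.
The seed is $(\alpha_i)_{i\in\{0,1\}^L}$ with $\alpha_i\in\F$, and $S$ is spanned by the bits of
\[
  G_i=\sum_{j=1}^L\alpha_{i^{(j)}}F_j(x_i),\qquad i\in\{0,1\}^L.
\]
The seed length and $\dim S$ are at most $2^Lb/\kappa=2(m+1)b$.

Let $e$ be a bit of $F_j$, and let $I=\{i:i_j=0\}$. Define
\[
  B\omega=\Big(\big(G_i-\alpha_{i^{(j)}}F_j(x_i)\big)_{i\in I},\ F_j\Big),\qquad
  M(v,F)=\big(v_i+\alpha_{i^{(j)}}F(x_i)\big)_{i\in I}.
\]
The matrix $B$ has $(m+2)b$ rows and depends only on $(\alpha_i)_{i\in I}$,
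whereas $M$ depends only on $(\alpha_i)_{i\notin I}$.
The kernel of $M$ has size $2^b$, and each of its nonzero vectors $(v,F)$ has $F\ne0$.
Such an $F$ is nonzero on at least $|I|-\kappa=m\kappa$ of the points $x_i$, $i\in I$,
so a fixed nonzero vector lies in $\ker M$ with probability at most $|\F|^{-m\kappa}=2^{-mb}$.
Since $\row(MB)\subseteq S$ and $e\in\row(B)$, we have
\[
  [S]-[S+e]=[S]\big([MB]-[B]\big)-[S+e]\big([MB]-[B]\big),
\]
which is a sum of two atoms of order $b$.
\end{proof}

\subsection{The Recursion}

\begin{lemma}\label{lem:round}
There is a constant $C_0\ge2$ such that for all integers $u\ge2$ and $b\ge C_0u$,
there is a $b$-sketch of $\F_2^{2^ub}$ with width $2^{C_0\log^2u}\,b$,
length $2^{C_0u}\,b^{C_0\log u}$, and seed length at most $C_0b$.
\end{lemma}
\begin{proof}
Fix $\theta$ with $\frac{\log(m+1)}{\log(m+2)}<\theta<1$, and a constant $u_*\ge2$ such that
\begin{equation}\label{eq:theta}
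  (m+2)^{\lfloor\theta v\rfloor}\ge4(v+3)(m+1)^v\qquad\text{for all }v\ge u_*.
\end{equation}
Let $u_1=u$ and $u_{j+1}=\lfloor\theta u_j\rfloor$, and let $t=O(\log u)$ be the first index with $u_t<u_*$.
Set $\beta_j=\lceil b/j^2\rceil$ and $k_j=(m+2)^{u_j}\beta_j$.
Since $\sum_jj^2u_j=O(u)$, a large $C_0$ ensures that $j^2u_j\le b$.
In particular, $u_j\le\beta_j$ and $b\le j^2\beta_j\le2b$ for $j<t$.

We construct a $b$-sketch $S_j$ of $\F_2^{k_j}$, with width $s_j$, length $\ell_j$ and locality $\lambda_j$,
by downward induction on $j$.
Let $S_t$ be the entire space, with empty certificates, so that $s_t=O(b)$, $\ell_t=1$ and $\lambda_t=0$.
For $j<t$, take the sketch of Lemma~\ref{lem:algebraic} with parameters $u_j$ and $\beta_j$,
and let $2\le\ell\le2^{O(u_j)}$ bound its length.
Its width is at most $k_{j+1}$, by~\eqref{eq:theta} and $\beta_{j+1}\ge\beta_j/4$.
Compose it with $S_{j+1}$ using Lemma~\ref{lem:compose},
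take $w=j^2$ independent copies $\overline S^{(1)},\dots,\overline S^{(w)}$ of the result,
and let $S_j$ be their sum.

Fix a standard basis vector $e$, and write $\eta_c=[\overline S^{(c)}]-[\overline S^{(c)}+e]=\xi_c+\xi'_c$ as in Lemma~\ref{lem:compose}.
Because $[0]-[e]$ is idempotent,
\begin{equation}\label{eq:product}
  [S_j]-[S_j+e]=\prod_{c=1}^w\eta_c
  =\prod_{c=1}^w\xi_c+\sum_{c=1}^w\xi_1\cdots\xi_{c-1}\,\xi'_c\,\eta_{c+1}\cdots\eta_w.
\end{equation}
By Observation~\ref{obs:atoms}(b), the product $\prod_c\xi_c$ is a sum of atoms of order $w\beta_j\in[b,2b]$
and locality $2(m+1)b$, with total length at most $\ell^w$.
In each remaining term, expand every $\xi$ into at most $\ell$ signed symbols and every $\eta$ into two,
and use Observation~\ref{obs:atoms}(a) to absorb them into the atoms of $\xi'_c$.
This does not affect the locality of those atoms.
Thus~\eqref{eq:product} gives a $b$-certificate, and
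\begin{align*}
  s_j&\le j^2\big(2s_{j+1}+O(b)\big),\\
  \lambda_j&\le\max\big\{2(m+1)b,\ \lambda_{j+1}+(m+1)\beta_j\big\},\\
  \ell_j&\le2^{O(j^2u_j)}\,b\,(s_{j+1}+b)\,\ell_{j+1}.
\end{align*}
The first recursion gives $s_j\le2^{O(\log^2u)}b$ for all $j$.
The second gives $\lambda_1=O(b)$, since $\sum_{j<t}\beta_j=O(b)$.
The third then gives $\ell_1\le2^{O(u+\log^3u)}b^{2t}\le2^{O(u)}b^{O(\log u)}$.

It remains to shorten the seed.
The certificates of $S_1$ contain at most $k_1\ell_1$ atoms,
and each comes with a set of at most $\lambda_1$ seed bits.
Let $\rho=\lambda_1+\lceil\log(k_1\ell_1)\rceil=O(b)$,
and choose a uniformly random binary matrix $A$ with $\rho$ columns and one row for each seed bit.
The rows indexed by any one of these sets are linearly dependent with probability less than $2^{\lambda_1-\rho}$,
so for some $A$ they are independent for all the sets.
Replace the seed by $Az$, with $z$ uniform in $\F_2^\rho$.
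This preserves the distribution of $(B,M_1,M_2,\dots)$ in each atom, and hence condition~(ii).
All the other requirements hold for every seed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
Let $u_1=\lceil\log k\rceil$ and $u_{i+1}=\lceil C_0\log^2u_i\rceil$, and take $C=2C_0$.
For $i=1,2,3$, Lemma~\ref{lem:round} gives a $b$-sketch of $\F_2^{2^{u_i}b}$
with width $2^{u_{i+1}}b$ and seed length $O(b)$.
Since $u_4=O((\log\log\log\log k)^2)$, we have $2^{u_4}\le\frac12\log b$ for large $k$.
Thus Lemma~\ref{lem:cube} gives a $b$-sketch of $\F_2^{2^{u_4}b}$ with width and seed length $O(b)$.

Compose these four sketches, starting from the last, by Lemma~\ref{lem:compose} with $\beta=b$.
In this case $\xi+\xi'$ is itself a $b$-certificate,
so each composition produces a $b$-sketch, again with width and seed length $O(b)$.
The first sketch has length $k^{C_0+o(1)}$.
The other lengths and the factors $8s(s'+a)$ are all $k^{o(1)}$, so the final length is at most $k^C$.
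\end{proof}

\section{From Metric Embeddings to Online Linear Maps}\label{sec:online}

In this section, we reduce both theorems to statements about linear maps.

\begin{definition}[Online map]
A \emph{tree of subspaces} assigns a finite-dimensional subspace $F_\tau$ of a normed space
to each node $\tau$ of a finite rooted tree, so that the subspaces increase along every branch.
An \emph{online map} of norm at most $K$ is a family of linear maps $T_\tau:F_\tau\to\ell_p^d$,
each of norm at most $K$ and each extending the map at the parent node.
\end{definition}

Maps on different branches need not agree.
The proof of the next lemma places the vectors of each depth on a much finer scale than those of the previous depth,
so that an averaged derivative in an early direction hardly depends on the later choices.

\begin{lemma}\label{lem:online}
Consider a tree of subspaces with root $o$, depth at most $k$, and $\Lambda$ leaves, where $k\ge1$,
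and suppose that all the subspaces have dimension at most $N$.
For every integer $D\ge1$, there is a finite set $X\subset\bigcup_\tau F_\tau$ with
\[
  \log|X|\le\log\Lambda+O\big(kN(N+\log D)\big)
\]
and the following property.
If $X$ embeds into $\ell_p^d$ with distortion $D$,
then for every random unit vector $y\in F_o$ with finitely many values,
there is an online map of norm at most $2D$ with $\E\|T_oy\|\ge\frac12$.
\end{lemma}
\begin{proof}
Build bases of the spaces $F_\tau$ from the root down,
each time adding a unit vector at distance $1$ from the span of the previous ones.
The last coefficient of a vector $x$ is then at most $\|x\|$ in absolute value,
and removing that term at most doubles the norm.
Hence the sum $|x|_1$ of the absolute values of its coefficients satisfies $\|x\|\le|x|_1\le2^N\|x\|$. Set
\[
  Q=20ND,\qquad R=2^{N+1}Q,\qquad H=4DR^2,\qquad H_t=H^{k+1-t},\qquad H_*=H^2H_0.
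\]
Let $X$ consist of the integer combinations of the basis of each leaf, with coefficients at most $4H_*$ in absolute value.
It has the stated size, and it contains every point at which the embedding $f$ is evaluated below.

For a node $\tau$, let $\xi_\tau$ be a random combination of its basis vectors,
where a vector added at depth $t$ gets an independent uniform coefficient in $\{0,\dots,H_t-1\}$.
For integer combinations $z\in F_o$ and $v\in F_\tau$, let
\[
  \Delta^z_\tau(v)=\E\big[f(z+\xi_\tau+v)-f(z+\xi_\tau)\big].
\]
For a basis vector $w$ added at node $\sigma$, define $T^zw=\Delta^z_\sigma(w)$,
and extend $T^z$ linearly along each branch.
These maps extend one another as required, and $\|T^zw\|\le D$.

We claim that for every integer combination $v\in F_\tau$ with $|v|_1\le R$,
\begin{equation}\label{eq:linear}
  \|\Delta^z_\tau(v)-T^zv\|\le1.
\end{equation}
Consider first a basis vector $w$ of $F_\tau$ that was added at depth $t$.
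The average over its coefficient telescopes, so that
$\Delta^z_\tau(w)=H_t^{-1}\E[f(z+\xi'+H_tw)-f(z+\xi')]$, where $\xi'$ is the rest of $\xi_\tau$.
The terms of depth greater than $t$ have total norm at most $NH_t/H$, and deleting them gives $T^zw$.
Hence $\|\Delta^z_\tau(w)-T^zw\|\le2DN/H$.
Now write $v$ as a sum of at most $R$ signed basis vectors, and split $\Delta^z_\tau(v)$ into the corresponding increments.
Translating $\xi_\tau$ by a partial sum changes its distribution by at most $R/H$ in total variation,
so each increment is within $2DR/H$ of $\pm\Delta^z_\tau(w)$.
The total error is at most $R(2DR+2DN)/H\le1$, which proves~\eqref{eq:linear}.

For a unit vector $x\in F_\tau$, let $x'$ be $Qx$ with its coefficients rounded to integers.
Then $|x'|_1\le R$, $\|x'-Qx\|\le N$, and $\|T^z(x'-Qx)\|\le ND$.
By~\eqref{eq:linear},
\[
  Q\|T^zx\|\le D(Q+N)+1+ND\le2DQ,
\]
so $T^z$ has norm at most $2D$.

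For the lower bound, round $y$ to $y'$ in the same way, and let $h=2DNH_0$.
Since $\|\xi_o\|\le NH_0$,
\[
  \Big\|\sum_{j=0}^{h-1}\Delta_o^{z+jy'}(y')\Big\|
  \ge\|f(z+hy')-f(z)\|-2DNH_0\ge h(\|y'\|-1).
\]
Choose the coefficients of $z$ uniformly in $\{0,\dots,H_*-1\}$.
The distributions of $z$ and $z+jy'$ differ by at most $hR/H_*$ in total variation,
and each summand has norm at most $DR$.
As $DR\cdot hR/H_*\le1$, we get $\E_z\|\Delta^z_o(y')\|\ge\|y'\|-2$.
By~\eqref{eq:linear},
\[
  Q\,\E_z\|T^zy\|\ge Q-N-3-ND\ge Q/2.
\]
Average over $y$ and fix the best $z$.
\end{proof}

\paragraph{The tree of subcubes.}
The following notation is used in the rest of the paper.
Let $k$ be large, and let $S$ be the $b$-sketch of Theorem~\ref{thm:sketch},
where $b$ is the least power of four that is at least $(C+3)\log k$.
Its $k$ certificates contain at most $k^{C+1}$ atoms in total, and
\begin{equation}\label{eq:budget}
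  k^{C+1}2^{-b}\le k^{-2}.
\end{equation}
Let $\nu$ be the distribution of a uniform element of $S$ under a random seed.
Let $\Gamma\subseteq V$ be the union, over all seeds, of the subspaces $S+e_i$ and of the subspaces $P+\row(B)$ of all the atoms.
The width and seed length are $O(\log k)$, and therefore $|\Gamma|\le\poly(k)$.

For a string $\tau\in\F_2^t$ with $0\le t\le k$, let $\one_\tau$ indicate that $\tau$ is a prefix of $\omega$, and define
\[
  F_\tau=\spn\{\one_{\tau'}\chi_\gamma:\ \tau'\text{ is a prefix of }\tau,\ \gamma\in\Gamma\}\subseteq L_p(\Omega).
\]
This \emph{tree of subcubes} has depth $k$ and $2^k$ leaves, and its subspaces have dimension $\poly(k)$.

\section{Lower Bound for $1<p<2$}\label{sec:below}

In this section, we prove Theorem~\ref{thm:below}. Choose $m\ge40/(2-p)$.
We follow the mean square of each output coordinate down the tree of subcubes.
The certificates show that it is almost additive when a subcube is halved.
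On the other hand, a single point contributes only $O(2^{-2k/p})$ to it, which is far less than $2^{-k}$.

\begin{lemma}\label{lem:below}
Every online map of norm at most $K$ on the tree of subcubes satisfies
\[
  \E_{\gamma\sim\nu}\|T_o\chi_\gamma\|_p^p\le K^p\big(d\,2^{-k(1-p/2)}+3k^{-2}\big).
\]
\end{lemma}
\begin{proof}
For a node $\tau$, a coordinate $r\le d$, and a subspace $U\subseteq\Gamma$, define
\[
  Q_\tau([U])_r=\E_{\gamma\in U}\big(T_\tau(\one_\tau\chi_\gamma)\big)_r^2,
\]
and extend $Q_\tau$ linearly to combinations of symbols.
For a vector $Q\in\mathbb R^d$ that depends on the seed, let $\mathcal N(Q)=\sum_r\E|Q_r|^{p/2}$.
This functional is subadditive, since $p/2<1$.

\begin{claim}\label{claim:below}
For every atom $\mu$ of the sketch and every $\tau\in\F_2^t$, we have $\mathcal N(Q_\tau(\mu))\le3K^p2^{-t}2^{-b}$.
\end{claim}
\begin{proof}
Use the notation of Definition~\ref{def:atom}, and condition on $B$ throughout.
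For $\gamma\in P$ and $\sigma\in\F_2^a$, the function $f_{\gamma,\sigma}=\one_\tau\chi_\gamma\one[B\omega=\sigma]$ lies in $F_\tau$.
Define
\[
  \alpha_r(\sigma)=\big(\E_{\gamma\in P}(T_\tau f_{\gamma,\sigma})_r^2\big)^{1/2},
  \qquad
  \bar\alpha_r(\sigma)=\big(\E\,\alpha_r(\sigma)^2\big)^{1/2},
\]
where the last expectation is over the seed.
The function $|f_{\gamma,\sigma}|$ does not depend on $\gamma$.
Applying Lemma~\ref{lem:MZ} for each $\sigma$ and summing, we get
\begin{equation}\label{eq:rows}
  \sum_r\sum_\sigma\bar\alpha_r(\sigma)^p\le K^p2^{-t}.
\end{equation}
A uniform element of $P+\row(M_iB)$ has the form $\gamma+zM_iB$, with $\gamma\in P$ and $z$ uniform and independent,
and $\one_\tau\chi_{\gamma+zM_iB}=\sum_\sigma(-1)^{zM_i\sigma}f_{\gamma,\sigma}$.
Expanding the square and averaging over $z$ gives
\[
  |Q_\tau(\mu)_r|
  =\Big|\sum_{\sigma,\sigma'}\phi(\sigma+\sigma')\,\E_{\gamma\in P}(T_\tau f_{\gamma,\sigma})_r(T_\tau f_{\gamma,\sigma'})_r\Big|
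  \le\sum_{\sigma,\sigma'}|\phi(\sigma+\sigma')|\,\alpha_r(\sigma)\alpha_r(\sigma').
\]
Fix $r$ with $\bar\alpha_r\ne0$, drop it from the notation, and normalize so that $\sum_\sigma\bar\alpha(\sigma)^p=1$.
Let $\theta=2^{-m\beta/5}$. Call $\sigma$ \emph{heavy} if $\bar\alpha(\sigma)\ge\theta$,
and let $\alpha'$ be the restriction of $\alpha$ to the other indices.
With norms taken in counting measure, $\E\|\alpha\|_2^2\le1$ and $\E\|\alpha'\|_2^2\le\theta^{2-p}$.
There are at most $\theta^{-2}$ heavy indices.
By condition~(ii), the event $\mathcal B$ that $\phi(\sigma+\sigma')\ne0$ for some heavy $\sigma,\sigma'$
thus has probability at most $\theta^{-4}\theta^5=\theta$.
By condition~(i), the matrix $(|\phi(\sigma+\sigma')|)_{\sigma,\sigma'}$ has operator norm at most $2^\beta$. Therefore
\[
  |Q_\tau(\mu)_r|\le2^\beta\one_{\mathcal B}\|\alpha\|_2^2+2^{\beta+1}\|\alpha\|_2\|\alpha'\|_2,
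\]
and H\"older's inequality gives
\[
  \E|Q_\tau(\mu)_r|^{p/2}\le2^\beta\theta^{1-p/2}+2^{\beta+1}\theta^{(1-p/2)p/2}
  \le3\cdot2^\beta\theta^{(2-p)/4}\le3\cdot2^{-\beta}.
\]
Undo the normalization, sum over $r$ using~\eqref{eq:rows}, and average over $B$.
\end{proof}

For $\tau\in\F_2^t$ and $e=e_{t+1}$, the indicators of the two children of $\tau$ are $\one_\tau(1\pm\chi_e)/2$.
Their products with $\chi_\gamma$, $\gamma\in S$, already lie in $F_\tau$, so the parallelogram law gives
\[
  Q_{\tau0}([S])+Q_{\tau1}([S])=Q_\tau([S+e]).
\]
Summing over the tree,
\[
  Q_o([S])=\sum_{|\tau|=k}Q_\tau([S])+\sum_{t<k}\sum_{|\tau|=t}Q_\tau\big([S]-[S+e_{t+1}]\big).
\]
Each coordinate of the first sum is at most $2^kK^22^{-2k/p}$,
so this sum contributes at most $dK^p2^{-k(1-p/2)}$ to $\mathcal N$.
Expand the second sum using the certificates.
By Claim~\ref{claim:below} and~\eqref{eq:budget}, it contributes at most $3K^pk^{-2}$.
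Finally, $\mathcal N(Q_o([S]))\ge\E_{\gamma\sim\nu}\|T_o\chi_\gamma\|_p^p$ by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:below}]
Apply Lemma~\ref{lem:online} to the tree of subcubes with $D=\lfloor k/10\rfloor$,
and obtain a set $X$ with $\log|X|\le k^{C_1}$ for some constant $C_1$.
Suppose that $X$ embeds into $\ell_p^d$ with distortion $D$, and take $y=\chi_\gamma$ with $\gamma\sim\nu$.
Lemma~\ref{lem:below} gives
\[
  \tfrac14\le2^{-p}\le\tfrac{k^2}{25}\big(d\,2^{-k(1-p/2)}+3k^{-2}\big),
\]
and hence $d\ge2^{k(1-p/2)}/k^2$.
Given $n$, choose $k=\lfloor(\log n)^{1/C_1}\rfloor$ and add arbitrary points to $X$.
The theorem follows with any $c<1/C_1$.
\end{proof}

\section{Lower Bound for $p>2$}\label{sec:above}

In this section, we prove Theorem~\ref{thm:above}. Choose $m\ge2(p+1)/(p-2)$.
Preserving the norms of individual characters is no obstacle in this range,
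so we argue differently, in two steps.
For a linear functional $A$ that is defined on the characters in the support of $\nu$, let
\[
  \|A\|_\nu=\max_{z\in\Omega}\big|\E_{\gamma\sim\nu}\,\chi_\gamma(z)\,A\chi_\gamma\big|
\]
be its largest correlation with evaluation at a point.
The first step uses the certificates to show that the coordinates of an online map have small correlations, unless $d$ is huge.
The second step uses Theorem~\ref{thm:pcpp} to show that a map with small correlations must contract some vectors.

\begin{lemma}\label{lem:above}
Let $A_1,\dots,A_d$ be the coordinates of $T_o$, for an online map of norm at most $K$ on the tree of subcubes. Then
\[
  \Big(\sum_r\|A_r\|_\nu^p\Big)^{1/p}\le K\big(d^{1/p}2^{-k/p}+k^{-2}\big).
\]
\end{lemma}
\begin{proof}
For $z\in\Omega$, let $[U]^z=\E_{\gamma\in U}\chi_\gamma(z)\chi_\gamma$.
This function indicates that $\omega$ and $z$ agree on all functionals in $U$,
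so the linear extension $\xi\mapsto\xi^z$ respects products.
For an atom $\mu$, we have
\[
  \mu^z(\omega)=\phi(B\omega+Bz)\,\E_{\gamma\in P}\chi_\gamma(z)\chi_\gamma(\omega).
\]
We first show that for every atom $\mu$ of the sketch and every $\tau\in\F_2^t$,
\begin{equation}\label{eq:atom-above}
  \sum_r\max_z\big|\big(T_\tau(\one_\tau\E\mu^z)\big)_r\big|^p\le K^p2^{-t}2^{-pb}.
\end{equation}
For $\sigma\in\F_2^a$, let $f_\sigma=\one_\tau\chi_\gamma\,\phi(B\omega+\sigma)\in F_\tau$,
where the seed is random and $\gamma$ is uniform in $P$.
Conditioning on $B$ and using the Cauchy--Schwarz and Jensen inequalities,
we bound the $r$-th term of~\eqref{eq:atom-above} by
\[
  \E_B\sum_\sigma\big(\E[(T_\tau f_\sigma)_r^2\mid B]\big)^{p/2}.
\]
By Lemma~\ref{lem:MZ}, the sum of these bounds over $r$ is at most
\[
  K^p2^{-t}\,\E_B\sum_v\big(\E[\phi(v)^2\mid B]\big)^{p/2}
  \le K^p2^{-t}\cdot2^\beta\cdot2^{-m\beta(p/2-1)},
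\]
where we used conditions~(i) and~(ii). Our choice of $m$ now gives~\eqref{eq:atom-above}.

Let $z_r$ attain the maximum in $\|A_r\|_\nu$, and let $\tau(r,t)$ be its prefix of length $t$.
Define $v_t\in\mathbb R^d$ by
\[
  (v_t)_r=\big(T_{\tau(r,t)}(\one_{\tau(r,t)}\E[S]^{z_r})\big)_r.
\]
Then $|(v_0)_r|=\|A_r\|_\nu$ and $|(v_k)_r|\le K2^{-k/p}$.
Since $\one_{\tau(r,t+1)}=\one_{\tau(r,t)}[e_{t+1}]^{z_r}$,
\[
  (v_t-v_{t+1})_r=\Big(T_{\tau(r,t)}\big(\one_{\tau(r,t)}\E\,([S]-[S+e_{t+1}])^{z_r}\big)\Big)_r.
\]
Expand the right-hand side into atoms.
Summing~\eqref{eq:atom-above} over the $2^t$ strings $\tau$,
we see that each atom contributes a vector of $\ell_p$ norm at most $K2^{-b}$.
By~\eqref{eq:budget}, $\|v_0-v_k\|_p\le Kk^{-2}$.
\end{proof}

\begin{lemma}\label{lem:test}
There are a constant $\eps\in(0,1)$, a subspace $W\subseteq L_p(\Omega)$ of dimension $\poly(k)$
that contains $\chi_\gamma$ for all $\gamma\in\supp\nu$,
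and random unit vectors $x,y\in W$ with $\poly(k)$ values each,
such that every linear functional $A$ on $W$ satisfies
\[
  \E|Ax|^p\le(1-\eps)\,\E|Ay|^p+\|A\|_\nu^p.
\]
\end{lemma}
\begin{proof}
The distribution $\nu$ is uniform on a list $\gamma_1,\dots,\gamma_M$, with repetitions, where $M\le\poly(k)$.
Apply Theorem~\ref{thm:pcpp} to $\mathcal C=\{(\gamma_i\omega)_{i\le M}:\omega\in\Omega\}$.
Every bit of a codeword and of its proof is a linear functional of $\omega$, that is, an element of $V$.
Let $U$ be spanned by the functionals that the verifier reads on a random run,
together with an independent $\gamma_*\sim\nu$. Thus $\dim U\le q+1$.
Let $W$ be spanned by the characters $\chi_\gamma$, for all $\gamma$ in all possible values of $U$.
Let $y=\chi_\gamma$ for a uniform $\gamma\in U$,
and let $x$ be $|U|^{1/p}$ times the indicator of a uniformly random coset of $U^\perp\subseteq\Omega$.
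Both are unit vectors in $W$.

Put $g(\gamma)=A\chi_\gamma$. Let $g_U$ be its restriction to $U$, and write $\|g_U\|_p^p=\E_{\gamma\in U}|g(\gamma)|^p$.
Given $U$, the expectations of $|Ax|^p$ and $|Ay|^p$ are, respectively, the two ends of the chain
\[
  \sum_\psi|\widehat{g_U}(\psi)|^p\le\Big(\sum_\psi\widehat{g_U}(\psi)^2\Big)^{p/2}\le\|g_U\|_p^p,
\]
where $\psi$ ranges over the characters of $U$.
The two ends are equal only if $g_U$ is a multiple of a character.
Call $U$ \emph{good} if $|g-g(0)\psi|<|g(0)|/10$ everywhere on $U$, for some character $\psi$.
The dimension of $U$ is bounded, so by compactness there is a constant $c_0>0$
such that for every bad $U$, the two ends differ by at least $c_0\|g_U\|_p^p$.

Let $\Phi=\E|Ay|^p$, so that $\E|Ax|^p\le\Phi$.
We may assume that $\E|Ax|^p>(1-\eps)\Phi$. Then $\Phi>0$ and
\[
  \E\big[\one_{U\text{ bad}}\|g_U\|_p^p\big]\le\eps\Phi/c_0.
\]
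For $\eps\le c_0/2$, the good subspaces contribute at least $\Phi/2$, and thus $\Phi\le2^{p+1}|g(0)|^p$.
Normalize $A$ so that $g(0)=1$.
Since $0\in U$, we have $1\le\max_U|g|\le2^{q+1}\|g_U\|_p^p$, and so for a small enough constant $\eps$,
\[
  \Pr[U\text{ bad}]\le\E\big[\one_{U\text{ bad}}\max\nolimits_U|g|\big]\le2^{q+p+2}\eps/c_0\le\min\{\delta,0.1\}.
\]
Define $w(\gamma)\in\F_2$ to be $1$ exactly when $g(\gamma)<0$,
and answer each query of the verifier by the value of $w$ on the corresponding functional.
If $U$ is good, then $w$ is linear on $U$, so the answers agree with some codeword and its proof, and the verifier accepts.
By Theorem~\ref{thm:pcpp}, there is $z\in\Omega$ with $\Pr[w(\gamma_*)=\gamma_*z]\ge0.9$.
Moreover, $\E|g(\gamma_*)-(-1)^{w(\gamma_*)}|\le0.1+2\cdot0.1$.
Hence $\|A\|_\nu\ge0.8-0.3=\frac12$, and $\|A\|_\nu^p\ge2^{-2p-1}\Phi\ge\eps\Phi$ for small $\eps$.
Therefore $\E|Ax|^p\le\Phi\le(1-\eps)\Phi+\|A\|_\nu^p$.
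\end{proof}

A tensor power amplifies the factor $1-\eps$ beyond any given distortion.

\begin{proof}[Proof of Theorem~\ref{thm:above}]
We may assume that $D$ is an integer.
Let $K=2D$, and choose $J=O(\log K)$ with $(1-\eps)^JK^p\le2^{-p-1}$.
Let $x_1,\dots,x_J$ and $y_1,\dots,y_J$ be independent copies of the vectors in Lemma~\ref{lem:test}.

We build a tree of subspaces in $L_p(\Omega^J)$, whose root has the subspace $W^{\otimes J}$.
For every $j\le J$, every value $v$ of $x_1\otimes\dots\otimes x_{j-1}$,
and every value $v'$ of $y_{j+1}\otimes\dots\otimes y_J$,
attach below the root a copy of the tree of subcubes, with the subspaces
\[
  W^{\otimes J}+v\otimes F_\tau\otimes v'.
\]
This tree has depth $k+1$ and $2^kk^{O(J)}$ leaves, and its subspaces have dimension $k^{O(J)}$.
Lemma~\ref{lem:online} gives a set $X$ with $\log|X|\le k^{O(J)}$.
Suppose that $X$ embeds into $\ell_p^d$ with distortion $D$.
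We obtain an online map of norm at most $K$, whose root map $T$ satisfies $\Phi_J\ge2^{-p}$, where
\[
  \Phi_j=\E\big\|T(x_1\otimes\dots\otimes x_j\otimes y_{j+1}\otimes\dots\otimes y_J)\big\|_p^p.
\]
Fix $j,v,v'$. The map $f\mapsto v\otimes f\otimes v'$ is an isometry,
so the corresponding copy yields an online map of norm at most $K$ on the tree of subcubes.
By Lemma~\ref{lem:above}, the functionals $A_rf=(T(v\otimes f\otimes v'))_r$ on $W$ satisfy
\[
  \sum_r\|A_r\|_\nu^p\le\eta,\qquad\text{where }\eta=K^p\big(d^{1/p}2^{-k/p}+k^{-2}\big)^p.
\]
Apply Lemma~\ref{lem:test} to each $A_r$, sum over $r$, and average over $v$ and $v'$,
to get $\Phi_j\le(1-\eps)\Phi_{j-1}+\eta$. Since $\Phi_0\le K^p$,
\[
  2^{-p}\le\Phi_J\le(1-\eps)^JK^p+\eta/\eps\le2^{-p-1}+\eta/\eps.
\]
Thus $\eta\ge\eps2^{-p-1}$, and so $d\ge\Omega(2^k/D^p)$ once $k$ is large in terms of $D$.
Given $n$, we can take $k=(\log n)^{\Omega(1/\log(2D))}$ and add arbitrary points to $X$, which proves the theorem.
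\end{proof}

\section{Future Directions}

\subparagraph*{The Exponent.}
We have not determined the exponent of $\log n$ in Corollary~\ref{cor:tight}.
The constant $c$ that our recursion produces is small, and we made no attempt to optimize it.
Does $\log\log d_p(n,D)/\log\log n$ converge, and if so, to what function of $p$?

\subparagraph*{Large Distortion for $p>2$.}
The exponent in Theorem~\ref{thm:above} decays with $D$, unlike the one in Theorem~\ref{thm:below}.
The loss comes from the tensor power, which plays the role of parallel repetition of the verifier.
Can it be avoided, perhaps even for distortion $(\log n)^c$?

\subparagraph*{A Direct Construction.}
The proof of Theorem~\ref{thm:sketch} uses two basic sketches and two nested recursions.
A construction in a single step would probably give a reasonable explicit value of $c$.

\end{document}
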